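\documentclass[11pt,reqno]{amsart}

\usepackage[a4paper, margin=2cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\Sq}{\mathcal{S}}
\newcommand{\VV}{\mathcal{V}}
\newcommand{\WW}{\mathcal{W}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ntr}{\overline{\operatorname{tr}}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[A sharp Hsia--Kitaoka--Kneser theorem for sums of squares]
{A sharp Hsia--Kitaoka--Kneser theorem\\ for sums of squares of linear forms}
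\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We determine, up to an absolute constant, how large the minimum of a positive definite integral
quadratic form must be to guarantee that the form is a sum of squares of integral linear forms.
Every form in $n$ variables with minimum at least $Cn^{2}\log n$ is such a sum, while some forms
with minimum at least $cn^{2}\log n$ are not.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

By Lagrange's theorem, every positive definite integral quadratic form in one variable is a sum of
squares of integral linear forms. In 1930 Mordell \cite{Mo1} proposed to study the same question
in $n$ variables, and called it a new Waring's problem. He and Ko \cite{Ko} proved that for $n\le5$
every such form is a sum of $n+3$ squares. For $n=6$, however, the form of the root lattice $E_6$
is not a sum of any number of squares \cite{Mo2}.

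The obstruction is not a local one, and it only affects forms that take small values.
Hsia--Kitaoka--Kneser \cite{HKK} proved that a positive definite form in at least $2n+3$ variables
represents every form in $n$ variables which it represents locally and whose minimum is large
enough. For $n=1$ this is Tartakowsky's theorem, which was made explicit by Hsia--Icaza \cite{HI}
and, over all totally real fields, by Kala--Man--Visser--Yatsyna \cite{KMVY}. Since a sum of
sufficiently many squares represents all integral forms in $n$ variables locally, every such form
of large minimum is a sum of squares.

How large the minimum has to be, as a function of $n$, is a basic quantitative question in
Mordell's problem. Estimates for it are the source of the bounds of Icaza \cite{Ic},
Kim--Oh \cite{KO}, and Beli--Chan--Icaza--Liu \cite{BCIL} for the quadratic Waring number $g(n)$,
the number of squares that suffices for all sums of squares in $n$ variables. The best published
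estimate that we know is that of \cite{BCIL}, where reduction theory is used to show that a minimum
of size $\exp(O(\sqrt n))$ is enough. Chan--Icaza \cite{CI} extended this to totally real fields.
In the other direction, the examples of Conway--Sloane \cite{CS}, which are multiples of unimodular
forms of large minimum, show that a minimum of order $n^{2}$ is necessary. Representations of forms
by forms have also been counted analytically, see \cite{Kit, DH}, but there the dimensions are
regarded as fixed.

In this paper we find the exact order of growth.

\subsection{The main result}

A quadratic form $f$ on $\Z^{n}$ is \emph{integral} if its Gram matrix has integer entries, and its
\emph{minimum} is its least value on $\Z^{n}\smallsetminus\{0\}$. We call $f$ a \emph{sum of squares}
if it is a sum of squares of linear forms with integer coefficients. Let $\mu(n)$ be the least
positive integer such that every positive definite integral form in $n$ variables with minimum at
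least $\mu(n)$ is a sum of squares.

\begin{theorem}\label{thm:main}
There are absolute constants $c,C>0$ such that, for all $n\ge2$,
\[
c\,n^{2}\log n\ \le\ \mu(n)\ \le\ C\,n^{2}\log n .
\]
\end{theorem}

For every $N\ge\max\{g(n),2n+3\}$, the number $\mu(n)$ is the optimal constant in the theorem of
Hsia--Kitaoka--Kneser for $x_1^{2}+\dots+x_N^{2}$. We do not address smaller $N$, and we make no
attempt to compute $c$ and $C$.

\subsection{The proof of Theorem \ref{thm:main}}

The lower bound is a counting argument (\S\ref{sec:lower}). For the upper bound, we will add the
squares of $m\asymp n\log n$ random linear forms with a discrete Gaussian distribution. Using the
circle method in mean square, we will show that almost all integral forms near $f/3$ are sums of
squares (\S\S\ref{sec:theta}--\ref{sec:almost}). Here ``almost all'' refers to a Wishart
distribution. This distribution is far from symmetric when $m$ is so small, so one cannot simply
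write $f$ as a sum of two typical forms. Instead we will couple three copies of it so that their
sum is constant (\S\ref{sec:coupling}), and round them to integral forms (\S\ref{sec:upper}).

The difficulty is that no logarithmic factor may be lost. On the minor arcs, the reverse Minkowski
theorem of Regev--Stephens-Davidowitz \cite{RS} would lose one. We replace it by a relative version
(Proposition \ref{prop:relative}), which we deduce from \cite{RS}, from the slicing theorem of
Klartag--Lehec \cite{KL}, and from the weak polynomial Freiman--Ruzsa theorem of
Gowers--Green--Manners--Tao \cite{GGMT}. The coupling uses Eldan's stochastic localization
\cite{El, LV}. The idea of balancing the increments of martingales against each other goes back to
Maurey \cite{Pi}, and it also appears in work on Talagrand's convexity problem \cite{So}. Finally,
the rounding needs the semistability of tensor products of Euclidean lattices. This was conjectured
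by Bost, and partial results are in \cite{An, BC}. As we know of no published proof, we include one
(Proposition \ref{prop:tensor}).

\section{Preliminaries}\label{sec:prelim}

The letters $c$ and $C$ denote positive absolute constants that may change from line to line.

\subsection{Matrices}
For a Euclidean space $V$, let $\Sym(V)$ be the space of symmetric operators on $V$, which we also
view as symmetric bilinear forms. It has the inner product $\langle S,T\rangle=\tr(ST)$, with norm
$|\cdot|$, and $\|\cdot\|$ is the operator norm. We put $\Sym_n:=\Sym(\R^{n})$ and $D:=n(n+1)/2$.

For a linear map $A$ with singular values $s_i$, put $H(A):=\prod_i\max\{1,s_i\}$. This is the largest
absolute value of a minor of $A$, of any size $j\ge0$, in any pair of orthonormal bases. We have
\begin{equation}\label{eq:H}
H(A+B)\le2^{\rank(A+B)}H(A)H(B).
\end{equation}
Indeed, a nonzero minor $\det(A'+B')$ has size $j\le\rank(A+B)$. After orthogonal changes of bases
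$A'$ is diagonal, and the determinant is then a sum of $2^{j}$ products of a minor of $A'$ and a
minor of $B'$.

\subsection{Lattices}
A \emph{lattice} $M$ is a discrete subgroup of a Euclidean space. Its dual $M^{*}$ and its covolume
$\det M$ are taken in its real span, the zero lattice has covolume $1$, and $\lambda_1(M)$ is the
length of a shortest nonzero vector. If $N\subset M$ is primitive, we identify $M/N$ with the
projection of $M$ to the orthogonal complement of $N$.

Let $M$ have rank $k$. By Minkowski's second theorem, it contains linearly independent vectors with
\begin{equation}\label{eq:mink}
|x_1|\cdots|x_k|\le k^{k/2}\det M .
\end{equation}
If $\lambda_1(M)\ge\lambda$, then comparing volumes of balls gives
\begin{equation}\label{eq:pack}
\#\{x\in M\mid|x|\le2^{j+1}\lambda\}\le(5\cdot2^{j})^{k}\qquad(j\ge0).
\end{equation}
Put $\rho_s(M):=\sum_{x\in M}e^{-\pi|x|^{2}/s^{2}}$. The following facts, where $N\subset M$ is
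primitive, are standard consequences of Poisson summation \cite[\S2]{RS}:
\begin{equation}\label{eq:rho}
\rho_s(M)=\frac{s^{k}}{\det M}\,\rho_{1/s}(M^{*}),\qquad\rho_s(M+y)\le\rho_s(M),\qquad
\rho_s(M)\le\rho_s(N)\,\rho_s(M/N).
\end{equation}
Moreover, for a positive definite operator $A$ on the span of $M$ we have
\begin{equation}\label{eq:stretch}
\rho_s(A^{-1}M)\le H(A)\,\rho_s(M).
\end{equation}
To see this, replace each eigenvalue $a$ of $A$ by $\max\{1,a\}$, which increases the left-hand side,
and use the first formula of \eqref{eq:rho} together with $\rho_{1/s}(AM^{*})\le\rho_{1/s}(M^{*})$.

We call $M$ \emph{sparse} if $\det N\ge1$ for every sublattice $N$, and \emph{semistable} if moreover
$\det M=1$. If $N$ and $M/N$ are sparse, then so is $M$. The \emph{slope} of $M\ne0$ is
$-\log\det M/\rank M$. Sublattices satisfy $\det(N\cap N')\det(N+N')\le\det N\det N'$, and $M$ has a
\emph{canonical filtration} $0=M_0\subset\dots\subset M_l=M$, in which the lattices $M_i/M_{i-1}$ are
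scalar multiples of semistable lattices and have slopes $\sigma_1>\dots>\sigma_l$ \cite{Gr}. Every
nonzero sublattice of $M$ has slope at most $\sigma_1$, and every nonzero quotient has slope at least
$\sigma_l$.

\begin{theorem}[\cite{RS, KL}]\label{thm:RS}
Let $M$ be a lattice of rank $k\ge1$.
\begin{enumerate}
\item If $M$ is sparse, then $\rho_{1/t}(M)\le3/2$ for $t=10(\log k+2)$.
\item If $M$ is semistable, then its covering radius is at most $C\sqrt k$.
\end{enumerate}
\end{theorem}

Part (1) is the main theorem of \cite{RS}, where semistable lattices are called stable. Part (2) is
deduced in \cite[\S6]{RS} from Bourgain's slicing conjecture, which is proved in \cite{KL}.

\begin{theorem}[{\cite[Theorem 1.3]{GGMT}}]\label{thm:PFR}
If a finite set $A\subset\Z^{k}$ satisfies $\#(A+A)\le e^{d}\#A$, then some subset $A'\subset A$ with
$\#A'\ge e^{-Cd}\#A$ lies in an affine subspace of dimension at most $Cd$.
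\end{theorem}

\subsection{Sums of squares}\label{subsec:dictionary}
To a lattice $\Lambda\subset\R^{n}$ of rank $n$ we attach
\[
L:=\Lambda^{*},\qquad\Gamma:=\sum_{x\in\Lambda}\Z\,xx^{T}\subset\Sym_n,\qquad
\Sq:=\Bigl\{\sum_{j=1}^{k}x_jx_j^{T}\Bigm|k\ge0,\ x_j\in\Lambda\Bigr\}\subset\Gamma .
\]
The lattice $\Gamma$ consists of the symmetric bilinear forms that are integral on $L\times L$, and
$t\in\Gamma$ lies in $\Sq$ exactly when the form $\ell\mapsto\langle t\ell,\ell\rangle$ on $L\cong\Z^{n}$ is
a sum of squares. Let $\Omega\subset L\otimes L$ be the lattice of symmetric bilinear forms that are
integral on $\Lambda\times\Lambda$. Then $2\Gamma^{*}$ is the sublattice of even forms, and it has index
$2^{n}$ in $\Omega$.

\subsection{Log-concave densities}\label{subsec:logconcave}
Let $X$ have a smooth density $u=e^{-U}$ on a Euclidean space, with
$\eta I\preceq\nabla^{2}U\preceq\eta'I$ and $\eta>0$. Integration by parts gives $\E\nabla U(X)=0$ and
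$\E\,\nabla U(X)\nabla U(X)^{T}\preceq\eta'I$. By the Cram\'er--Rao and Brascamp--Lieb inequalities,
$I/\eta'\preceq\operatorname{Cov}X\preceq I/\eta$. The logarithmic Sobolev inequality
\begin{equation}\label{eq:LSI}
\int u'\log(u'/u)\le\frac1{2\eta}\int u'\,|\nabla\log(u'/u)|^{2}
\end{equation}
holds for smooth probability densities $u'$, and
$\PP(|\langle X-\E X,z\rangle|>s)\le2e^{-\eta s^{2}/2}$ for unit vectors $z$. See \cite{BGL}.

\section{The lower bound}\label{sec:lower}

In this section we will find a region that contains more integral forms than sums of squares.

\begin{proof}[Proof of the lower bound in Theorem \textup{\ref{thm:main}}]
We may assume that $n$ is large. By the Conway--Thompson theorem \cite[Ch.~II, Theorem 9.5]{MH}, there
is a lattice $\Lambda=\Lambda^{*}\subset\R^{n}$ with $\lambda_1(\Lambda)^{2}\ge cn$. By \eqref{eq:pack},
there is an absolute constant $\beta$ with $\sum_{0\ne x\in\Lambda}e^{-\beta|x|^{2}}\le1/2$. Put
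$d:=\lfloor n\log n/(20\beta)\rfloor\ge n$. The number of $t\in\Sq$ with $\tr t\le3dn$ is at most
\[
e^{3\beta dn}\sum_{k\ge0}\Bigl(\sum_{0\ne x\in\Lambda}e^{-\beta|x|^{2}}\Bigr)^{k}\le2\,n^{3n^{2}/20}.
\]

Let us measure volume on $\Sym_n$ by the entries on and above the diagonal, so that $\Gamma$ has
covolume $1$. A random symmetric matrix with independent uniform entries in $[-1,1]$ has operator
norm at most $C\sqrt n$ with probability at least $1/2$ \cite[\S4.4]{Ve}. Hence the symmetric convex
body $\{e\in\Sym_n\mid\|e\|\le d\}$ has volume at least $\frac12(2d/(C\sqrt n))^{D}$. By van der Corput's
form of Minkowski's theorem, it contains at least $\frac12(d/(C\sqrt n))^{D}\ge n^{n^{2}/5}$ points
$e\in\Gamma$. As $I\in\Gamma$, each of them gives a point $t=2dI+e\in\Gamma$ with
$dI\preceq t\preceq3dI$. One of these points is not in $\Sq$, and the corresponding form has minimum at
least $d\,\lambda_1(\Lambda^{*})^{2}\ge c\,n^{2}\log n$.
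\end{proof}

\section{Sparse lattices}\label{sec:sparse}

In this section we will prove two results on sparse lattices. The first is needed on the minor
arcs, and the second for the rounding in \S\ref{sec:upper}.

\subsection{A relative reverse Minkowski inequality}

\begin{lemma}\label{lem:sparse}
There is an absolute constant $C_1\ge1$ such that, for every sparse lattice $M$ of rank $k$, we have
$\rho_{\sqrt2}(M)\le C_1^{k}$ and the covering radius of $M^{*}$ is at most $C_1\sqrt k$.
\end{lemma}

\begin{proof}
Suppose first that $M$ is semistable. Then so is $M^{*}$, and the second assertion is
Theorem \ref{thm:RS}(2). The Voronoi cell $\VV$ of $M$ is symmetric, has volume $1$, and lies in the
ball of radius $C\sqrt k$. Therefore
\[
2^{k/2}=\sum_{x\in M}\int_{\VV}e^{-\pi|x+z|^{2}/2}\,dz\ge\rho_{\sqrt2}(M)\int_{\VV}e^{-\pi|z|^{2}/2}\,dz
\ge\rho_{\sqrt2}(M)\,e^{-Ck}.
\]
In general, the quotients of the canonical filtration of $M$ are semistable lattices scaled by
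factors at least $1$, and their duals are the quotients of a filtration of $M^{*}$. Along a filtration,
$\rho_{\sqrt2}$ is submultiplicative and the square of the covering radius is subadditive.
\end{proof}

\begin{proposition}\label{prop:relative}
For every $\eps>0$ there is $K(\eps)$ such that every sparse lattice $M$, of any rank, satisfies
\[
\log\rho_{\sqrt2}(M)\le\eps\bigl(1+\log\rho_K(M)\bigr)\qquad\text{for all }K\ge K(\eps).
\]
\end{proposition}

\begin{proof}
Choose $k_0>0$ with $e^{-k_0}\le\eps/2$. Let $J\ge1$ be an integer, let $K\ge2^{J}$, and put
\[
k:=k_0+\log\rho_K(M),\qquad A_i:=\{x\in M\mid|x|\le2^{i+1}\sqrt k\}\quad(0\le i\le J).
\]
Then $\#A_J\le e^{4\pi k}\rho_K(M)\le e^{14k}$. So some $i<J$ satisfies $\#A_{i+1}\le e^{d}\#A_i$ with
$d:=14k/J$. As $A_i+A_i\subset A_{i+1}$, Theorem \ref{thm:PFR} gives a set $A'\subset A_i$ with
$\#A'\ge e^{-Cd}\#A_i$ that lies in a coset of a linear subspace $Y$ of dimension at most $Cd$.

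Translates of $A'$ by elements of different cosets of $Y$ are disjoint. Hence $A_i$ meets at most
$\#A_{i+1}/\#A'\le e^{Cd}$ cosets of $Y$. By \eqref{eq:rho} and Lemma \ref{lem:sparse}, each coset
contributes at most $\rho_{\sqrt2}(M\cap Y)\le e^{Cd}$ to $\rho_{\sqrt2}(M)$. The points outside $A_i$
have $|x|^{2}>4k$, so they contribute at most $e^{-\pi k}\rho_2(M)\le e^{-k_0}$. Thus
$\log\rho_{\sqrt2}(M)\le Ck/J+\eps/2$, and it remains to take $J$ large in terms of $\eps$.
\end{proof}

\subsection{Tensor products}

For a sublattice $G$ of a lattice $E$, let $P_G$ be the orthogonal projection onto the span of $G$.
Let $(E_i)$ be the canonical filtration of $E$, with slopes $\sigma_i$, and put
\[
A_E:=\sum_i\sigma_i\,(P_{E_i}-P_{E_{i-1}}),\qquad\text{so that}\quad\tr A_E=-\log\det E .
\]

\begin{lemma}\label{lem:slopeop}
\begin{enumerate}
\item Every sublattice $G\subset E$ satisfies $-\log\det G\le\tr(A_EP_G)$.
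\item For every lattice $M$ there is $c_M$ such that $\|A_{M\otimes W}-I\otimes A_W\|\le c_M$ for all
lattices $W$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Put $G_i:=G\cap E_i$. The injection $G_i/G_{i-1}\to E_i/E_{i-1}$ does not increase lengths, and so
$-\log\det G\le\sum_i\sigma_i(\rank G_i-\rank G_{i-1})$. Now sum by parts and use
$\rank G_i\le\tr(P_{E_i}P_G)$, which is an equality for the last index.

(2) For $t\in\R$, let $E^{t}$ be the largest $E_i$ with $\sigma_i\ge t$, or $0$ if there is none. A
homomorphism $E\to E'$ of norm at most $e^{a}$ maps $E^{t}$ into $(E')^{t-a}$. Otherwise the image of
$E^{t}$ in $E'/(E')^{t-a}$ would be a nonzero sublattice of slope at least $t-a$, which is impossible.

Let $E=M\otimes W$. A basis of $M$ gives inclusions $W\to E$ and coordinate projections $E\to W$, whose
norms are at most $e^{c_M}$ for some $c_M$ independent of $W$. Therefore
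$M\otimes W^{t+c_M}\subset E^{t}\subset M\otimes W^{t-c_M}$ for all $t$. The claim follows from
$A_E=\int_0^{\infty}P_{E^{t}}\,dt-\int_{-\infty}^{0}(I-P_{E^{t}})\,dt$.
\end{proof}

\begin{proposition}\label{prop:tensor}
If $M$ and $N$ are sparse, then so is $M\otimes N$.
\end{proposition}

\begin{proof}
By the canonical filtrations, it suffices to treat semistable $M$ and $N$. Suppose that there is a
counterexample, and fix ranks for which one exists and whose sum is least. Semistable lattices of
given rank form a compact set by Mahler's criterion, and the least covolume of a sublattice depends
continuously on a lattice. So we can choose $M$, $N$, and $F\subset M\otimes N$ such that $\det F<1$ is
as small as possible. (An extremal argument of this kind is also used in \cite{RS}.)

No sublattice $0\ne M'\ne M$ has covolume $1$. Otherwise $M'\otimes N$ and $(M/M')\otimes N$ would be
sparse by the choice of the ranks, and so would $M\otimes N$. Hence $e^{sB}M$ is semistable for every
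symmetric $B$ of trace zero and all small $s$. The derivative of $\log\det((e^{sB}\otimes I)F)$ at $s=0$
is $\tr((B\otimes I)P_F)$, and it must vanish. The same holds for $N$. Writing $\ntr$ for the trace
divided by the dimension, and $\delta:=\ntr P_F$, we conclude that both partial traces of
$P_F-\delta I$ vanish.

Now let $W:=N^{\otimes k}$ and $E:=M\otimes W$. For $1\le i\le k$, let $G_i\cong F\otimes N^{\otimes(k-1)}$ be
the sublattice of $E$ obtained by placing $F$ in the product of $M$ and the $i$-th copy of $N$. It has
the same slope $\sigma>0$ as $F$. Put $Q_i:=P_{G_i}-\delta I$ and $Q:=\frac1k\sum_iQ_i$. As $\tr A_E=0$,
Lemma \ref{lem:slopeop}(1) gives $\delta\sigma\le\ntr(A_EQ)$. Taking the partial trace over $M$, we see
that $\ntr((I\otimes A_W)Q)=0$. Taking it over the $i$-th copy of $N$, we see that $\ntr(Q_iQ_j)=0$ for
$j\ne i$, and so $\ntr(Q^{2})\le1/k$. By Lemma \ref{lem:slopeop}(2),
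\[
0<\delta\sigma\le\ntr\bigl((A_E-I\otimes A_W)Q\bigr)\le c_M/\sqrt k ,
\]
which is false for large $k$.
\end{proof}

\section{A bound for theta functions}\label{sec:theta}

In this section we will bound the generating function of the circle method in terms of a rational
approximation to its argument (Proposition \ref{prop:theta}).

\subsection{Setup}\label{subsec:setup}
For the rest of the paper, $K\ge2$ and $C_0\ge1$ are sufficiently large absolute constants,
\[
m:=\lceil C_0\,n\log n\rceil ,
\]
and $n$ is sufficiently large in terms of $K$ and $C_0$. In particular $m\le n^{2}$. The constants $c$
and $C$ depend neither on $K$ nor on $C_0$. We use the notation of \S\ref{subsec:dictionary} for a
lattice $\Lambda$ whose dual satisfies
\begin{equation}\label{eq:hyp}
\lambda_1(L)\ge4K\sqrt n,\qquad\det L\le n^{2n}.
\end{equation}
By \eqref{eq:pack}, this implies
\begin{equation}\label{eq:small}
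\rho_{\sqrt2K}(L)\le2,\qquad\rho_{\sqrt2}(\tfrac12L)\le1+e^{-4K^{2}n}.
\end{equation}
For $\Theta\in\Sym_n$ put
\[
\theta(\Theta):=\frac1{\rho_1(\Lambda)}\sum_{x\in\Lambda}e^{-\pi|x|^{2}+\pi i\langle\Theta x,x\rangle},\qquad
\theta_0(\Theta):=\int_{\R^{n}}e^{-\pi|x|^{2}+\pi i\langle\Theta x,x\rangle}\,dx=\det(I-i\Theta)^{-1/2}.
\]
Let $\psi(t):=(1+t^{2})^{-1/2}\max\{1,|t|\}^{1/4}$. This is a decreasing function of $|t|$, and
$\psi(t)\le2^{-1/2}|t|^{-1/4}$ for $|t|\ge1$. For a linear map $T$ with singular values $s_i$ put
$\Psi(T):=\prod_i\psi(s_i)$, so that $|\theta_0|^{2}=\Psi H^{-1/4}$. Finally put $J_0:=1$ and
\[
J_k:=\int_{T\in\Sym_k,\ \|T\|\le1}\Psi(T)^{m}\,dT\qquad(1\le k\le n).
\]

\subsection{Two elementary estimates}

\begin{lemma}\label{lem:count}
Let $1\le r\le n$. Every sublattice $L_1\subset L$ of rank $r$ has $\det L_1\ge(4K)^{r}$. If $s\ge2n$, then
$\sum(\det L_1)^{-s}\le K^{-rs}$, where the sum is over the primitive sublattices of rank $r$.
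\end{lemma}

\begin{proof}
The first assertion follows from \eqref{eq:mink}. A primitive sublattice is determined by the
vectors in \eqref{eq:mink}, so the sum is at most the $r$-th power of
\[
\sum_{0\ne\ell\in L}(|\ell|/\sqrt n)^{-s}\le(4K)^{-s}\sum_{j\ge0}(5\cdot2^{j})^{n}2^{-js}\le K^{-s}.\qedhere
\]
\end{proof}

Recall Weyl's integration formula: a function $F$ on $\Sym_k$ that depends only on the eigenvalues
$t_i$ has integral $c_k\int_{\R^{k}}F\prod_{i<j}|t_i-t_j|\,dt$. Here $c_0=1$, and the ratio
$c_k/c_{k-1}=2^{(k-1)/2}\operatorname{vol}(S^{k-1})/(2k)$ lies between $n^{-Cn}$ and $n^{Cn}$ for
$1\le k\le n$.

\begin{lemma}\label{lem:integrals}
For $1\le k\le n$ we have $J_{k-1}\le n^{Cn}J_k$ and
$\int_{T\in\Sym_k,\,\|T\|>1}\Psi(T)^{m}\,dT\le2^{-m/3}J_k$.
\end{lemma}

\begin{proof}
On $[-1/m,1/m]$ we have $\psi^{m}\ge1/2$, and for every $a\in\R$ the mean of $\log|t-a|$ over this
interval is at least $-\log(em)$. Restricting the last eigenvalue to this interval and using Jensen's
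inequality, we get $J_k\ge(c_k/c_{k-1})\,m^{-1}(em)^{1-k}J_{k-1}$. This gives the first assertion.

Now suppose that exactly $j\ge1$ eigenvalues have absolute value greater than $1$. The factors
$|t_i-t_{i'}|$ that involve one of them have product at most $\prod_{|t_i|>1}(2|t_i|)^{k-1}$, and
$\int_{|t|>1}(2|t|)^{k-1}\psi(t)^{m}\,dt\le2^{k-m/2}$. So the integral is at most
\[
\sum_{j=1}^{k}\binom kj\frac{c_k}{c_{k-j}}\,2^{j(k-m/2)}J_{k-j}\le J_k\sum_{j\ge1}\bigl(n^{Cn}2^{-m/2}\bigr)^{j}
\le2^{-m/3}J_k ,
\]
because $C_0$ is large.
\end{proof}

\subsection{Rational approximation}
For a subspace $V\subset\R^{n}$, we write $\Theta_V\in\Sym(V)$ for the restriction of the bilinear form
$\Theta$ to $V$. If $V$ is spanned by a sublattice $\Lambda_1\subset\Lambda$, then
\begin{equation}\label{eq:h}
h(\Lambda_1):=\frac{\det\Lambda_1}{\det\Lambda}=q\det L_1,\qquad\text{where}\quad
q:=[\Lambda\cap V:\Lambda_1],\quad L_1:=L\cap V^{\perp}.
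\end{equation}

\begin{proposition}\label{prop:theta}
For every $\Theta\in\Sym_n$ there are a sublattice $\Lambda_1\subset\Lambda$, with span $V$, and
$T\in\Sym(V)$ such that $\Theta_V-T$ is integral on $\Lambda_1\times(\Lambda\cap V)$ and
\[
|\theta(\Theta)|^{2}\le e^{1/50}\,h(\Lambda_1)^{-1/2}\,\Psi(T).
\]
\end{proposition}

\begin{proof}
\emph{Step 1: a symplectic lattice.} Expand $|\theta(\Theta)|^{2}$ as a sum over $x,x'\in\Lambda$, put
$a:=x-x'$, and apply Poisson summation to $(x+x')/2\in\Lambda+a/2$. This gives
\[
\rho_1(\Lambda)^{2}|\theta(\Theta)|^{2}=\frac{2^{-n/2}}{\det\Lambda}\sum_{a\in\Lambda,\ \ell\in L}
(-1)^{\langle a,\ell\rangle}e^{-\pi(|a|^{2}+|\Theta a+\ell|^{2})/2}.
\]
As $\rho_1(\Lambda)\ge1/\det\Lambda$, it follows that
\begin{equation}\label{eq:weyl}
|\theta(\Theta)|^{2}\le2^{-n/2}\det\Lambda\cdot\rho_{\sqrt2}(\LL),\qquad
\LL:=\{(a,\Theta a+\ell)\mid a\in\Lambda,\ \ell\in L\}\subset\R^{2n}.
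\end{equation}
The lattice $\LL$ has covolume $1$, and it is self-dual for the symplectic form
$\langle a,y'\rangle-\langle a',y\rangle$. Hence, if $N\subset\LL$ is primitive and $N^{\circ}\subset\LL$ is its
symplectic complement, then $\LL/N^{\circ}$ is isometric to $N^{*}$, and $\det N^{\circ}=\det N$.

The sublattices of $\LL$ of least covolume, among those of all ranks, are primitive and closed under
intersection. Let $N$ be the smallest of them. Then $N^{\circ}$ is another one, so $N\subset N^{\circ}$, and
both $N^{\circ}/N$ and $\LL/N^{\circ}\cong N^{*}$ are sparse.

\emph{Step 2: the definition of $\Lambda_1$ and $T$.} Let $\Lambda_1$ be the image of $N$ under
$(a,y)\mapsto a$, and $V$ its span. Put $r:=n-\dim V$ and $h:=h(\Lambda_1)$. The kernel $N_0$ of this map on
$N$ can be viewed as a sublattice of $L$, and it is orthogonal to $V$ because $N\subset N^{\circ}$. We have
$N/N_0=\{(a,Sa)\mid a\in\Lambda_1\}$ for a linear map $S\colon V\to\R^{n}$, and so
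\begin{equation}\label{eq:detN}
\det N=\det\Lambda\cdot h\cdot\det N_0\cdot\det(I+S^{T}S)^{1/2}.
\end{equation}
Let $T$ be the composition of $S$ with the orthogonal projection to $V$. If $(a,\Theta a+\ell)\in N$, then
$\langle Ta,x\rangle=\langle\Theta a+\ell,x\rangle$ for all $x\in V$. Hence $\Theta_V-T$ is integral on
$\Lambda_1\times(\Lambda\cap V)$, and $T$ is symmetric because $N\subset N^{\circ}$. The singular values of $T$
are at most those of $S$, and so $\Psi(S)\le\Psi(T)$.

\emph{Step 3: the Gaussian sum of $N^{*}$.} We first bound $\rho_K(N^{*})\le\rho_K((N/N_0)^{*})\,\rho_K(N_0^{*})$.
By \eqref{eq:rho}, \eqref{eq:small}, and Lemma \ref{lem:count},
\[
\rho_K(N_0^{*})=K^{\rank N_0}\det N_0\cdot\rho_{1/K}(N_0)\le2(\det N_0)^{2}.
\]
The lattice $(N/N_0)^{*}$ is isometric to $(I+S^{T}S)^{-1/2}\Lambda_1^{*}$. We apply \eqref{eq:stretch} with
$A=((I+S^{T}S)/2)^{1/2}$, for which $H(A)\le H(S)$, and obtain
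$\rho_K((N/N_0)^{*})\le H(S)\rho_{K'}(\Lambda_1^{*})$ with $K':=\sqrt2K$. Moreover
\[
\rho_{K'}(\Lambda_1^{*})=K'^{\,n-r}\det\Lambda_1\cdot\rho_{1/K'}(\Lambda_1)
\le h\,K'^{\,n}\det\Lambda\cdot\rho_{1/K'}(\Lambda)=h\,\rho_{K'}(L)\le2h .
\]
Thus $\rho_K(N^{*})\le4e^{2\kappa}$, where $e^{\kappa}:=h\,H(S)\det N_0\ge1$. As $K$ is large,
Proposition \ref{prop:relative} applies with $\eps=1/300$, and it gives
\begin{equation}\label{eq:Ndual}
\rho_{\sqrt2}(N^{*})^{2}\le e^{2\eps(3+2\kappa)}\le e^{1/50+\kappa/4}.
\end{equation}

\emph{Step 4: conclusion.} The lattice $N$ has rank between $n-r$ and $n$, so $N^{\circ}/N$ has rank at
most $2r$. By \eqref{eq:rho} and Lemma \ref{lem:sparse},
\[
\rho_{\sqrt2}(\LL)\le\rho_{\sqrt2}(N)\,\rho_{\sqrt2}(N^{\circ}/N)\,\rho_{\sqrt2}(N^{*})
\le\frac{2^{n/2}}{\det N}\,C_1^{2r}\rho_{\sqrt2}(N^{*})^{2}.
\]
Together with \eqref{eq:weyl}, \eqref{eq:detN}, and \eqref{eq:Ndual}, this yields
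$|\theta(\Theta)|^{2}\le e^{1/50}C_1^{2r}h^{-3/4}\Psi(S)$. Finally $h\ge(4K)^{r}$ by \eqref{eq:h} and
Lemma \ref{lem:count}, and so $C_1^{2r}\le h^{1/4}$ for large $K$.
\end{proof}

\section{Almost all forms are sums of squares}\label{sec:almost}

In this section we will apply the circle method in mean square. Let $w$ be the density on $\Sym_n$ of
$\sum_{j=1}^{m}x_jx_j^{T}$, where the $x_j\in\R^{n}$ are independent with density $e^{-\pi|x|^{2}}$. This is
a Wishart density, proportional to $(\det t)^{(m-n-1)/2}e^{-\pi\tr t}$ on the positive definite cone, and
$\int w(t)e^{\pi i\langle\Theta,t\rangle}dt=\theta_0(\Theta)^{m}$. Put
\[
\nu:=w^{2}\Big/\int w^{2}.
\]

\begin{proposition}\label{prop:almost}
If \eqref{eq:hyp} holds, then $\det\Gamma\cdot\sum_{t\in\Gamma\smallsetminus\Sq}\nu(t)\le e^{-K^{2}n}$.
\end{proposition}

\begin{lemma}\label{lem:Omega}
If $R\in\Omega$ has rank $r\ge1$, then $H(R)\ge(4K)^{2r}$, and in particular $\|R\|>2$. Moreover
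$\sum_{0\ne R\in\Omega}H(R)^{-m/16}\le1$.
\end{lemma}

\begin{proof}
The image of $R$ is the span $Y$ of a primitive sublattice $L_1\subset L$ of rank $r$. In a basis of $L_1$
we have $R=\sum_{i,j}a_{ij}\ell_i\ell_j^{T}$ with a nonsingular integer matrix $(a_{ij})$. The product of the
nonzero eigenvalues of $R$ is therefore $\det(a_{ij})(\det L_1)^{2}$, and so
$H(R)\ge(\det L_1)^{2}\ge(4K)^{2r}$.

Fix $L_1$ and put $s:=n+2$. The unit balls in $\Sym(Y)$ around the forms $R$ that belong to $L_1$ are
disjoint, they have volume at least $r^{-r^{2}}$, and $H\le2^{r}H(R)$ on the ball around $R$ by
\eqref{eq:H}. Hence the sum of $H(R)^{-s}$ over these $R$ is at most
\[
2^{rs}r^{r^{2}}\int_{\Sym_r}H(T)^{-s}\,dT\le n^{Cnr},
\]
where we used Weyl's formula and $|t_i-t_j|\le2\max\{1,|t_i|\}\max\{1,|t_j|\}$. As
$H(R)^{-m/16}\le H(R)^{-s}(\det L_1)^{-m/10}$, Lemma \ref{lem:count} bounds the whole sum by
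$\sum_{r\ge1}(n^{Cn}K^{-m/10})^{r}\le1$.
\end{proof}

\begin{proof}[Proof of Proposition \textup{\ref{prop:almost}}]
We work on the torus $\Sym_n/2\Gamma^{*}$, of volume $2^{D}/\det\Gamma$, whose characters are
$e^{\pi i\langle\Theta,t\rangle}$ for $t\in\Gamma$. The Fourier coefficients of $\theta^{m}$ vanish outside $\Sq$.
Those of the periodization of $\theta_0^{m}$ are $\det\Gamma\cdot w(t)$, by Fourier inversion. If $F$ is the
difference of these two functions, Parseval's identity gives
$\det\Gamma\cdot\sum_{t\notin\Sq}w(t)^{2}\le2^{-D}\|F\|_2^{2}$. On the other hand
$\int w^{2}=2^{-D}\int|\theta_0|^{2m}\ge2^{-D}J_n$. So it suffices to show that
$\|F\|_2^{2}\le e^{-K^{2}n}J_n$.

Let $\mathcal B:=\{T\mid\|T\|\le1\}$. The \emph{major arcs} $R+\mathcal B$ with $R\in\Omega$ are disjoint by
Lemma \ref{lem:Omega}. We write $F=F_1+F_2-F_3$, where $F_2$ is the restriction of $\theta^{m}$ to the
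complement of the major arcs, and $F_3$ is the periodization of the restriction of $\theta_0^{m}$ to the
complement of $\mathcal B$. Then $F_1$ is supported on the major arcs.

\emph{The major arcs.} Let $R\in\Omega$ and $T\in\mathcal B$. There is $\ell\in L$ with
$\langle Rx,x\rangle\equiv\langle\ell,x\rangle\pmod2$ for all $x\in\Lambda$, and $\ell\in2L$ exactly when
$R\in2\Gamma^{*}$. By Poisson summation,
\[
\theta(R+T)=\frac{\theta_0(T)}{\rho_1(L)}\sum_{y\in L+\ell/2}e^{-\pi y^{T}(I-iT)^{-1}y}.
\]
The real part of $(I-iT)^{-1}$ is $(I+T^{2})^{-1}\succeq\frac12I$. Put $\delta:=e^{-4K^{2}n}$. By
\eqref{eq:small}, the ratio $\theta(R+T)/\theta_0(T)$ is within $2\delta$ of $1$ if $R\in2\Gamma^{*}$, and within
$\delta$ of $0$ otherwise. Hence
\[
\|F_1\|_2^{2}\le\bigl(16m^{2}\delta^{2}+2^{n}\delta^{2m}\bigr)J_n\le e^{-4K^{2}n}J_n .
\]

\emph{The minor arcs.} By Proposition \ref{prop:theta},
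\[
|F_2(\Theta)|^{2}\le e^{m/50}\sum_{\Lambda_1}h(\Lambda_1)^{-m/2}\sum_{B}\Psi(\Theta_V-B)^{m},
\]
where $B$ runs through the symmetric forms on $V$ that are integral on $\Lambda_1\times(\Lambda\cap V)$, and
where for $\Lambda_1=\Lambda$ we keep only the terms with $\|\Theta-B\|>1$. The right-hand side is
$\Omega$-periodic, and we integrate it over $\Sym_n/\Omega$. For $\Lambda_1=\Lambda$, the inner sum has
integral at most $2^{-m/3}J_n$ by Lemma \ref{lem:integrals}.

Let $\Lambda_1\ne\Lambda$, let $q$ and $L_1$ be as in \eqref{eq:h}, and put $r:=\rank L_1$. Restriction to $V$
maps $\Omega$ onto the lattice $\Omega_V$ of integral symmetric forms on $\Lambda\cap V$. We have
$\det\Omega=2^{n(n-1)/4}(\det\Lambda)^{-n-1}$, and likewise for $\Omega_V$. So \eqref{eq:hyp} gives
\[
\det\Omega/\det\Omega_V\le2^{nr/2}(\det L)^{r}(\det L_1)^{n-r+1}\le n^{3nr}(\det L_1)^{n}.
\]
The forms $B$ fall into at most $q^{n}$ classes modulo $\Omega_V$, because
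$\operatorname{Hom}(\Lambda\cap V,\Z^{n-r})$ has index $q^{n-r}$ in $\operatorname{Hom}(\Lambda_1,\Z^{n-r})$.
By Lemma \ref{lem:integrals}, the integral of the inner sum is thus at most
\[
q^{n}\,\frac{\det\Omega}{\det\Omega_V}\int_{\Sym(V)}\Psi^{m}\le2\,q^{n}n^{Cnr}(\det L_1)^{n}J_n .
\]
For given $L_1$ and $q$ there are at most $q^{n}$ lattices $\Lambda_1$ (see, e.g., \cite[Lemma 7.7]{KMVY}
for the dual statement). Summing by means of Lemma \ref{lem:count}, and recalling that
$[\Omega:2\Gamma^{*}]=2^{n}$, we get
\[
\|F_2\|_2^{2}\le2^{n}e^{m/50}J_n\Bigl(2^{-m/3}+2\sum_{q\ge2}q^{2n-m/2}
+4\sum_{r\ge1}\bigl(n^{Cn}K^{n-m/2}\bigr)^{r}\Bigr)\le e^{-m/8}J_n .
\]

\emph{The tail of $\theta_0^{m}$.} Let $G$ equal $|\theta_0|^{m}=\Psi^{m/2}H^{-m/8}$ outside $\mathcal B$ and $0$
on $\mathcal B$. Then $\|F_3\|_2^{2}\le\sum_{R\in\Omega}\int_{\Sym_n}G(T)G(T+R)\,dT$. By \eqref{eq:H} and
Lemma \ref{lem:Omega}, we have $H(T)H(T+R)\ge2^{-\rank R}H(R)\ge H(R)^{1/2}$. So the Cauchy--Schwarz
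inequality and Lemmas \ref{lem:integrals} and \ref{lem:Omega} give
\[
\|F_3\|_2^{2}\le\sum_{R\in\Omega}H(R)^{-m/16}\int_{\|T\|>1}\Psi(T)^{m}\,dT\le2^{1-m/3}J_n .
\]
As $m/n\to\infty$, the three estimates together prove the proposition.
\end{proof}

\section{A coupling with constant sum}\label{sec:coupling}

In this section we will decompose a log-concave density into narrow pieces in three dependent ways,
in such a manner that the barycenters of the three pieces always have the same sum. We will then
show that this applies to a small modification of $\nu$.

For a probability density $u$ on $\R^{D}$, a number $s\ge0$, and $y\in\R^{D}$, let $u_{s,y}$ be the
probability density proportional to $e^{\langle y,x\rangle-s|x|^{2}/2}u(x)$, and let $a(s,y)$ be its mean.

\begin{lemma}\label{lem:coupling}
Let $u=e^{-U}$ be a smooth probability density with mean $\bar u$ such that
$\eta I\preceq\nabla^{2}U\preceq\frac65\eta I$ for some $\eta>0$. For every $\tau>0$ there are random vectors
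$y_1,y_2,y_3$ such that $\E\,u_{\tau,y_i}=u$ for each $i$ and, almost surely,
\[
a(\tau,y_1)+a(\tau,y_2)+a(\tau,y_3)=3\bar u .
\]
\end{lemma}

\begin{proof}
Let $A(s,y)$ be the covariance matrix of $u_{s,y}$, which is also the derivative of $a(s,y)$ in $y$. By
\S\ref{subsec:logconcave},
\begin{equation}\label{eq:cov}
\tfrac56I\preceq(\eta+s)A(s,y)\preceq I .
\end{equation}
We recall the basic properties of stochastic localization \cite{El, LV}. If $B$ is a standard Brownian
motion and $y(s)$ solves $dy=a(s,y)\,ds+dB$ with $y(0)=0$, then $\E\,u_{s,y(s)}=u$ for all $s$, and
$d\bigl(a(s,y(s))\bigr)=A(s,y(s))\,dB$.

Given $s,y_1,y_2,y_3$, put $A_i:=A(s,y_i)$ and
\[
S:=\tfrac12(A_3^{2}-A_1^{2}-A_2^{2}),\qquad\Sigma:=\begin{pmatrix}A_1^{2}&S\\S&A_2^{2}\end{pmatrix}.
\]
By \eqref{eq:cov}, we have $(\eta+s)^{2}A_i^{2}\succeq\frac{50}{72}I$ and $(\eta+s)^{2}\|S\|\le\frac{47}{72}$. So
$\Sigma$ is positive definite. Let $W$ be a standard Brownian motion in $\R^{2D}$, and consider the system
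\[
\begin{pmatrix}dM_1\\dM_2\end{pmatrix}=\Sigma^{1/2}dW,\qquad dM_3=-dM_1-dM_2,\qquad
dy_i=a(s,y_i)\,ds+A_i^{-1}dM_i,\qquad y_i(0)=0 .
\]
Its coefficients are smooth, the drift is Lipschitz, and the diffusion coefficients are bounded. So it
has a solution for all $s$. The quadratic variation of $M_i$ grows at the rate $A_i^{2}$; for $i=3$ this
holds because $A_1^{2}+A_2^{2}+2S=A_3^{2}$. By L\'evy's theorem, each $\int A_i^{-1}dM_i$ is a standard Brownian
motion. Thus each $y_i$ is a stochastic localization process, and $d\bigl(a(s,y_i)\bigr)=dM_i$. Since
$\sum_idM_i=0$, the vectors $y_i(\tau)$ have the required properties.
\end{proof}

Put $b:=m-n-1$ and $t_0:=b/(2\pi)$, and let $\WW(\beta):=\{t\in\Sym_n\mid\|t-t_0I\|\le\beta t_0\}$.

\begin{lemma}\label{lem:modify}
There is a smooth probability density $u=e^{-U}$ on $\Sym_n$, depending only on $n$ and $m$, such that:
\begin{enumerate}
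\item $\eta I\preceq\nabla^{2}U\preceq\frac65\eta I$ with $0<\eta\le C/m$.
\item The mean of $u$ is $\alpha I$ with $m/10\le\alpha\le m$.
\item The complement of $\WW(1/100)$ has mass at most $e^{-cm}$, and $u\le2\nu$ on $\WW(1/50)$.
\end{enumerate}
\end{lemma}

\begin{proof}
On the positive definite cone, $\nu(t)$ is proportional to $\exp(-b\tr\chi_0(t/t_0))$, where
$\chi_0(x)=x-\log x$. Choose a smooth function $\chi$ on $\R$ that agrees with $\chi_0$ on $[0.98,1.02]$ and
satisfies $0.92\le\chi''\le1.1$. Let $u(t)$ be proportional to $\exp(-b\tr\chi(t/t_0))$. The eigenvalues
of the Hessian of $t\mapsto\tr\chi(t)$ are divided differences of $\chi'$ \cite[\S V.3]{Bh}. So (1) holds with
$\eta:=0.92\,b/t_0^{2}$.

Let $X$ have density $u$. By orthogonal invariance, $\E X=\alpha I$ for some $\alpha$. We apply the tail
bound of \S\ref{subsec:logconcave} to the unit vectors $zz^{T}$, where $z$ runs through a $\frac14$-net of
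the unit sphere with at most $9^{n}$ points. This gives
\begin{equation}\label{eq:tail}
\PP\bigl(\|X-\alpha I\|>\beta t_0\bigr)\le2\cdot9^{n}e^{-b\beta^{2}/9}\qquad(\beta>0),
\end{equation}
and hence $\E\|X-\alpha I\|=o(t_0)$ as $n\to\infty$. From $\E\nabla U(X)=0$ we get $\E\tr\chi'(X/t_0)=0$, and
therefore $\chi'(\alpha/t_0)=o(1)$. As $\chi'(1)=0$, it follows that $\alpha/t_0\to1$. This proves (2) and,
by \eqref{eq:tail}, the first part of (3).

Finally, $\nu$ is the density of $GG^{T}/(4\pi)$ for a standard Gaussian matrix $G$ of size
$n\times(2m-n-1)$. As $m/n\to\infty$, it gives mass at least $1/2$ to $\WW(1/50)$ \cite[\S4.6]{Ve}. The
ratio $u/\nu$ is constant on this set, so it is at most $2$ there.
\end{proof}

\section{The upper bound}\label{sec:upper}

In this section we will round the coupling of \S\ref{sec:coupling} to the lattice $\Gamma$, and then
finish the proof of Theorem \ref{thm:main}. Let $u$, $U$, $\eta$, and $\alpha$ be as in
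Lemma \ref{lem:modify}.

\begin{proposition}\label{prop:center}
If \eqref{eq:hyp} holds and $3\alpha I\in\Gamma$, then $3\alpha I\in\Sq$.
\end{proposition}

\begin{proof}
\emph{Step 1: the lattice $\Gamma$.} The lattice $\frac12L$ is sparse by Lemma \ref{lem:count}, and
$\Gamma^{*}\subset\frac12L\otimes\frac12L$. So $\Gamma^{*}$ is sparse by Proposition \ref{prop:tensor}. By
Lemma \ref{lem:sparse}, $\Gamma$ has a measurable fundamental domain $\VV$ inside the ball of radius $Cn$.
We write $[x]\in\VV$ for the representative of $x$ modulo $\Gamma$.

Put $\tau:=(10(\log D+2))^{-2}$. Let $Z$ be a Gaussian vector in $\Sym_n$, with any mean, whose covariance is
scalar and at least $\frac3{4\tau}I$. By Poisson summation and Theorem \ref{thm:RS}(1),
\begin{equation}\label{eq:uniform}
[Z]\text{ has density at most }\frac{\rho_{\sqrt\tau}(\Gamma^{*})}{\det\Gamma}\le\frac3{2\det\Gamma}
\text{ on }\VV .
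\end{equation}

\emph{Step 2: three random lattice points.} Let $y_1,y_2,y_3$ be given by Lemma \ref{lem:coupling}. Let
$G_3$ and $G'$ be centered Gaussian vectors with covariance $\tau^{-1}I$, independent of each other and of
the $y_i$. Put $G_1:=(-G_3+\sqrt3G')/2$, $G_2:=(-G_3-\sqrt3G')/2$, and
\[
X_i:=a(\tau,y_i)+G_i,\qquad\xi_1:=[X_1],\quad\xi_2:=[X_2],\quad\xi_3:=-\xi_1-\xi_2,\qquad t_i:=X_i-\xi_i .
\]
Then $\sum_it_i=\sum_iX_i=3\alpha I$, all three points $t_i$ lie in $\Gamma$, and $|\xi_i|\le Cn$. It suffices to
show that $\PP(t_i\notin\Sq)<1/3$ for each $i$. Fix $i$, and drop it from the notation.

\emph{Step 3: comparison of densities.} Given $y_1,y_2,y_3$, the vector $X$ has the Gaussian density
$\gamma_y$ with mean $a(\tau,y)$ and covariance $\tau^{-1}I$. Put
\[
F_y:=\log(\gamma_y/u_{\tau,y}),\qquad g_y:=\int\nabla U\cdot u_{\tau,y}.
\]
Integration by parts gives $g_y=y-\tau a(\tau,y)$, and so $\nabla F_y=\nabla U-g_y$. The densities $\gamma_y$
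and $u_{\tau,y}$ have the same mean, both have covariance at most $\tau^{-1}I$, and $\nabla U$ is
$\frac65\eta$-Lipschitz. Hence
\[
\E|\nabla F_y(X)|^{2}\le3\eta^{2}D/\tau\le C,\qquad\E F_y(X)\le C\log^{2}n ,
\]
where the second bound follows from the first and from \eqref{eq:LSI} for $u_{\tau,y}$. The negative part
of $F_y(X)$ has expectation at most $\E e^{-F_y(X)}=1$. So Markov's inequality shows that, with probability
$1-o(1)$,
\begin{equation}\label{eq:good1}
\gamma_y(X)\le e^{n}u_{\tau,y}(X).
\end{equation}
As $\E\,u_{\tau,y}=u$, the probability that \eqref{eq:good1} holds and $X\notin\WW(1/100)$ is at most
$e^{n-cm}$. Since $|\xi|\le Cn\le t_0/100$, it follows that $t\in\WW(1/50)$ with probability $1-o(1)$.

Next, Jensen's inequality and \S\ref{subsec:logconcave} give
$\E\,g_yg_y^{T}\preceq\int\nabla U\,\nabla U^{T}u\preceq\frac65\eta I$. Applying \eqref{eq:uniform} conditionally
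on $y_1,y_2,y_3$, we get $\E\langle g_y,\xi_j\rangle^{2}\le C\eta n^{2}\le Cn$ for $j=1,2$. So
$|\langle g_y,\xi\rangle|\le n$ with probability $1-o(1)$. Also $|\nabla F_y(X)|\le C$ with probability at least
$9/10$. When both bounds hold,
\[
U(t)-U(X)\le|\langle g_y,\xi\rangle|+|\nabla F_y(X)|\,|\xi|+\tfrac35\eta|\xi|^{2}\le C_2n ,
\]
where $C_2$ is an absolute constant that does not depend on $K$. By Lemma \ref{lem:modify}(3), we conclude
that with probability at least $9/10-o(1)$ we have both \eqref{eq:good1} and
\begin{equation}\label{eq:good2}
u(X)\le2e^{C_2n}\nu(t).
\end{equation}

\emph{Step 4: the exceptional set.} Let $\mathcal E$ be the event that \eqref{eq:good1} and \eqref{eq:good2}
hold and $t\notin\Sq$. If $i\in\{1,2\}$, then $t$ is a function of $X$ whose fibers have volume $\det\Gamma$.
To bound $\PP(\mathcal E)$, we replace the density of $X$ by $e^{n}u_{\tau,y}$ using \eqref{eq:good1}, average
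over $y$, and apply \eqref{eq:good2} on each fiber. This gives
\[
\PP(\mathcal E)\le2e^{(1+C_2)n}\det\Gamma\sum_{t\in\Gamma\smallsetminus\Sq}\nu(t).
\]
If $i=3$, then $t=X+\xi_1+[-X-\xi_1]$. For each value of $\xi_1$, this is again a function of $X$ whose fibers
have volume $\det\Gamma$. Given $y_1,y_2,y_3$ and $G_3$, the vector $X_1$ is Gaussian with covariance
$\frac3{4\tau}I$. So by \eqref{eq:uniform}, the conditional law of $\xi_1$ is at most $3/2$ times the uniform
law on $\VV$, and the same bound holds with an additional factor $3/2$.

In all cases, Proposition \ref{prop:almost} gives $\PP(\mathcal E)\le3e^{(1+C_2-K^{2})n}=o(1)$, as $K$ is
large. Therefore $\PP(t\notin\Sq)\le1/10+o(1)<1/3$.
\end{proof}

\begin{proof}[Proof of the upper bound in Theorem \textup{\ref{thm:main}}]
Adding to a form a large multiple of the square of a new variable shows that $\mu(n)\le\mu(n+1)$. So we
may assume that $n$ is large. Put
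\[
\mu:=\lceil48K^{2}\alpha n\rceil ,
\]
which is at most an absolute constant times $n^{2}\log n$. Suppose that some positive definite integral
form $f$ on $\Z^{n}$ with minimum at least $\mu$ is not a sum of squares, and choose such a form with the
least determinant. We realize $(\Z^{n},f)$ as a lattice $L_f\subset\R^{n}$, so that $f(\ell)=|\ell|^{2}$.

We claim that $\lambda_1(L_f^{*})^{2}>1/(\mu+1)$. Otherwise let $0\ne x\in L_f^{*}$ have $|x|^{2}\le1/(\mu+1)$, and
put $f'(\ell):=f(\ell)-\langle x,\ell\rangle^{2}$. This form is integral and positive definite, it has smaller
determinant than $f$, and it is not a sum of squares. If $\langle x,\ell\rangle=0$, then $f'(\ell)=f(\ell)$. If
not, then $f'(\ell)\ge\mu\langle x,\ell\rangle^{2}\ge\mu$ by the Cauchy--Schwarz inequality. So $f'$ has minimum at
least $\mu$, which contradicts the choice of $f$.

Now put $L:=(3\alpha)^{-1/2}L_f$ and $\Lambda:=L^{*}$. Then
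\[
\lambda_1(L)^{2}\ge\frac{\mu}{3\alpha}\ge16K^{2}n,\qquad\lambda_1(\Lambda)^{2}\ge\frac{3\alpha}{\mu+1}\ge\frac1{n^{2}} .
\]
By \eqref{eq:mink}, the second bound gives $\det L\le n^{3n/2}$, and so \eqref{eq:hyp} holds. In the notation
of \S\ref{subsec:dictionary}, the form $f$ corresponds to $3\alpha I\in\Gamma$. By
Proposition \ref{prop:center}, it is a sum of squares. This contradiction shows that $\mu(n)\le\mu$.
\end{proof}

\end{document}
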